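\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[left=2.6cm,right=2.6cm,top=2.7cm,bottom=2.7cm]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RN}{\mathbb{R}^N}
\newcommand{\RNm}{\mathbb{R}^{N,m}}
\newcommand{\PS}{\mathcal{S}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Vol}{Vol}

\title[On the maximal volume of spacelike submanifolds]
{On the maximal volume of spacelike submanifolds:\\ a Blaschke-Santal\'o inequality in every signature}
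\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider spacelike submanifolds of the pseudo-Euclidean space $\RNm$, with quadratic form $Q(x,y)=|x|^2-|y|^2$. We prove that a closed connected spacelike submanifold $\Sigma$ of the pseudo-sphere $\{Q=1\}$, of dimension $N-1\geq2$ and with barycenter $b$, satisfies
\[
\Vol(\Sigma)\leq \Vol(\mathbb S^{N-1})\,\big(1-Q(b)\big)^{\frac{N-1}{2}},
\]
with equality only for round spheres. We also prove that the isodiametric inequality and Shannon's entropy inequality hold, with their Euclidean constants, on every weakly spacelike subset of $\RNm$. No assumption is made on the slope, the curvature or the codimension. In signature $(N,N)$ these results contain the Blaschke-Santal\'o inequality, and they extend the affine isoperimetric inequality from gradients of convex functions to monotone operators.
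\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $K\subset\RN$ be a convex body with centroid at the origin, and let $K^\circ$ be its polar. The Blaschke-Santal\'o inequality states that
\begin{equation}\label{eq:BS}
|K|\,|K^\circ|\leq\omega_N^2,
\end{equation}
where $\omega_N$ is the volume of the unit ball (see e.g. \cite[Chapter 10]{Sch}). Polarity is defined by the quadratic form $x\cdot\xi$ on $\RN\times\RN$, which has signature $(N,N)$, and the geometry of this form has proved useful in convexity. For instance, when $\partial K$ is smooth and positively curved, the set
\begin{equation}\label{eq:SigmaK}
\Sigma_K=\{(x,\xi)\in K\times K^\circ;\ x\cdot\xi=1\}
\end{equation}
is a closed spacelike submanifold of the quadric $\{x\cdot\xi=1\}$. Kuperberg \cite{Kup} derived a \emph{lower} bound for $|K||K^\circ|$ from an inequality for general spacelike and timelike submanifolds of quadrics, in arbitrary signature. In this paper we show that the sharp \emph{upper} bound \eqref{eq:BS} is also a special case of a theorem on spacelike submanifolds, in which convexity plays no role.

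We denote by $\RNm$ the space $\RN\times\R^m$, with $N,m\geq1$, endowed with
\[
\la X,X'\ra=x\cdot x'-y\cdot y',\qquad Q(X)=\la X,X\ra,
\]
where $X=(x,y)$ and $X'=(x',y')$. We keep $|\cdot|$ for Euclidean norms. A vector is \emph{timelike} if $Q(X)<0$. A submanifold, or an affine plane, is \emph{spacelike} if $Q$ is positive definite on its tangent spaces. We also need nonsmooth objects.

\begin{definition}
A Borel set $M\subset\RNm$ is called
\begin{itemize}
\item \emph{weakly spacelike} if $Q(X-X')\geq0$ for all $X,X'\in M$;
\item \emph{uniformly spacelike} if, for some $c>0$, $Q(X-X')\geq c|X-X'|^2$ for all $X,X'\in M$.
\end{itemize}
\end{definition}

A weakly spacelike set is the graph of a $1$-Lipschitz map $u$ from a subset of $\RN$ to $\R^m$. It carries the $N$-dimensional volume measure
\begin{equation}\label{eq:dA}
dA=\sqrt{\det(I-Du^TDu)}\ dx,
\end{equation}
which is invariant under the isometries of $\RNm$. Barycenters of sets and of submanifolds are always taken with respect to their volume measure. By a \emph{flat ball} we mean a closed ball of a spacelike affine $N$-plane, for the metric induced by $Q$.

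Consider first the pseudo-sphere $\PS=\{X\in\RNm;\ Q(X)=1\}$, which is de Sitter space when $m=1$. The slice $\PS\cap\{y=y_0\}$ is a round sphere of radius $(1+|y_0|^2)^{1/2}$. Thus the volume of the equator $\{y=0\}$ increases if we displace it in a timelike direction, whereas it decreases if we make it oscillate rapidly. Central symmetry rules out the first kind of deformation, and this leads to the following problem.

\begin{question}\label{q1}
Let $\Sigma\subset\PS$ be a closed connected spacelike submanifold of dimension $N-1\geq 2$ with $\Sigma=-\Sigma$. Is it true that $\Vol(\Sigma)\leq N\omega_N$?
\end{question}

We have not seen the question stated in this generality, but particular cases and close relatives of it belong to two separate theories. For the submanifolds \eqref{eq:SigmaK} the volume is the centro-affine surface area of $K$, and the answer is given by the centro-affine isoperimetric inequality (see \cite{Lut}). For $m=1$, the isoperimetric inequality of Lambert and Scheuer \cite{LS} compares a closed spacelike hypersurface of a generalized Robertson-Walker space with the slice enclosing the same spacetime volume. For curves in the de Sitter plane there is the Lorentzian Fenchel theorem of Ye, Ma and Wang \cite{YMW}. When $m\geq2$, a general $\Sigma$ bounds no region and comes from no convex body, so these results do not apply.

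A second problem concerns the volume of a weakly spacelike set in terms of its size. The monotonicity formula of Bartnik and Simon \cite[Sect. 2]{BS} shows that, on a maximal hypersurface, a relatively compact Lorentz ball $\{Q(X-X_0)<R^2\}$ centered at a point of the hypersurface has volume at most $\omega_NR^N$. The condition on the mean curvature cannot be dropped, as the hyperboloid shows for $N\geq3$. One may hope that a bound in terms of the \emph{Lorentz diameter}
\[
D(M):=\sup_{X,X'\in M}\sqrt{Q(X-X')}
\]
needs no such condition.

\begin{question}\label{q2}
Do flat balls have the largest volume among the weakly spacelike sets of given Lorentz diameter?
\end{question}

As far as we know, for $N\geq2$ this was open already in Minkowski space. The inequalities of Bahn and Ehrlich \cite{BE} involve the volume of an enclosed spacetime region, and the isoperimetric inequality of Tsai and Wang \cite{TW} has a constant which depends on the slope.

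On the side of convexity, \eqref{eq:BS} has been extended in several directions. Among them are the functional affine isoperimetric inequalities of \cite{CFG}, Fathi's transport-entropy inequality \cite{Fa}, and the inequality for many functions conjectured by Kolesnikov and Werner \cite{KW} and proved by Nakamura and Tsuji \cite{NT2}. The spacelike sets behind these results are supports of optimal transport plans (see \cite{KMW} for this point of view), and so they are described by convex potentials. The results below need no potential.

\medbreak

We answer both questions in the affirmative. For the first one we obtain a sharp inequality which does not require any symmetry.

\begin{theorem}\label{thm:sphere}
Let $N\geq3$ and $m\geq1$. Let $\Sigma$ be a closed connected smooth $(N-1)$-manifold, immersed in $\PS$ as a spacelike submanifold, and let $b$ be its barycenter. Then
\begin{equation}\label{eq:sphere}
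\Vol(\Sigma)\leq N\omega_N\big(1-Q(b)\big)^{\frac{N-1}{2}}.
\end{equation}
Equality holds if and only if $\Sigma$ is the intersection of $\PS$ with a spacelike affine $N$-plane.
\end{theorem}

\begin{theorem}\label{thm:ball}
Let $M\subset\RNm$ be a weakly spacelike set of positive volume.
\begin{itemize}
\item[(i)] If $M$ is bounded, $M\subset\{Q\leq R^2\}$ for some $R>0$, and the barycenter of $M$ is not timelike, then $\Vol(M)\leq\omega_NR^N$.
\item[(ii)] If $D(M)<\infty$, then $\Vol(M)\leq\omega_N\big(D(M)/2\big)^N$.
\end{itemize}
If $M$ is uniformly spacelike, equality holds if and only if $M$ coincides, up to a set of zero volume, with a flat ball: of center $0$ and radius $R$ in {\rm(i)}, of diameter $D(M)$ in {\rm(ii)}.
\end{theorem}

Part (i) contains \eqref{eq:BS}, see Remark \ref{rem:BS}. The condition on the barycenter cannot be removed, because of the flat balls $\{y=y_0,\ |x|^2\leq R^2+|y_0|^2\}$. Both theorems are deduced from the following form of Shannon's inequality.

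\begin{theorem}\label{thm:entropy}
Let $M\subset\RNm$ be weakly spacelike and let $f\,dA$ be a probability measure on $M$ with $\int_M|X|^2f\,dA<\infty$. Set $b=\int_MXf\,dA$ and $\sigma^2=\int_MQ(X-b)f\,dA$. Then $\sigma^2\geq0$ and
\begin{equation}\label{eq:entropy}
h(f):=-\int_Mf\log f\ dA\leq\frac N2\log\frac{2\pi e\,\sigma^2}{N}.
\end{equation}
If $M$ is uniformly spacelike, equality holds if and only if $M$ lies in a spacelike affine $N$-plane and $f\,dA$ is an isotropic Gaussian measure on that plane.
\end{theorem}

By Minty's correspondence \cite{Mi}, the weakly spacelike sets of signature $(N,N)$ are the graphs of monotone operators. Recall that a map $T$ from an open set $\Omega\subset\RN$ to $\RN$ is monotone if $(x-x')\cdot(T(x)-T(x'))\geq0$ for all $x,x'\in\Omega$. Such a map is locally bounded and differentiable almost everywhere (see \cite{AA}). We write $D^sT$ for the symmetric part of $DT$.

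\begin{corollary}\label{cor:monotone}
Every monotone map $T:\Omega\to\RN$ satisfies
\begin{equation}\label{eq:mon1}
\int_\Omega\sqrt{\det D^sT}\ dx\leq\frac{\omega_N}{2^N}\sup_{x,x'\in\Omega}\big[(x-x')\cdot(T(x)-T(x'))\big]^{\frac N2}.
\end{equation}
If $\Omega=\RN$ and $T$ is odd, then
\begin{equation}\label{eq:mon2}
\int_{\RN}e^{-\frac12x\cdot T(x)}\sqrt{\det D^sT}\ dx\leq(2\pi)^{\frac N2}.
\end{equation}
\end{corollary}

When $T$ is the gradient of an even convex function, \eqref{eq:mon2} is one of the affine isoperimetric inequalities of \cite{CFG}. Every linear map with positive definite symmetric part gives equality in \eqref{eq:mon2}.

\medbreak

The proof of Theorem \ref{thm:entropy} uses the mean curvature flow. A gradient estimate keeps the flow spacelike for all times, and Huisken's monotonicity formula \cite{Hu} holds with the opposite sign, because the normal bundle is negative definite. Both facts are known: see Li and Salavessa \cite{LiS}, Lambert and Lotay \cite{LL} and Thorpe \cite{Th}, and Ecker \cite{Ec} for related work in codimension one. We combine them with the observation that the evolving graph meets every timelike plane $\{x=x_0\}$. Hence the center of Huisken's kernel can be chosen to differ from $b$ by a timelike or zero vector, and such a displacement can only lower the second moment. Flow proofs of the affine isoperimetric and Blaschke-Santal\'o inequalities were given by Andrews \cite{An} and by Nakamura and Tsuji \cite{NT1}, with the affine normal flow and the heat flow respectively.

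Theorem \ref{thm:sphere} follows by passing to the cone over $\Sigma$, after a conformal normalization modelled on the Santal\'o point. For Theorem \ref{thm:ball}(i) we add two space dimensions and use Archimedes' projection of the sphere onto the ball. For part (ii) we prove a Brunn-Minkowski inequality for spacelike sets (Proposition \ref{prop:BM}), adapting the transport argument of McCann \cite{Mc}.

Two shortcuts which come to mind do not work. Projecting onto $\RN$ increases the volume, but it also increases the distances, so the Euclidean inequalities do not give the bounds above. Replacing a monotone map $T$ by the optimal map with the same marginals increases the mean of $x\cdot T(x)$, which is again the wrong direction. In fact \eqref{eq:mon2} is false with $DT$ in place of $D^sT$: take $N=2$ and $T(x)=\varepsilon x+(-x_2,x_1)$. We also note that we characterize equality only for uniformly spacelike sets.

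\medbreak

The paper is organized as follows. Sect. 2 collects the facts on spacelike graphs that we use, and Sect. 3 contains the main estimate. Theorems \ref{thm:entropy}, \ref{thm:sphere} and \ref{thm:ball} are proved in Sect. 4, 5 and 6 respectively, and monotone operators are treated in Sect. 7. The Appendix gives the gradient estimate and the existence result for the flow.

\section{Spacelike graphs in pseudo-Euclidean space}

Let $\Pi\subset\RNm$ be a spacelike linear $N$-plane. Its orthogonal complement is negative definite. We decompose vectors as $Z=Z^\top+Z^\perp$, with $Z^\top\in\Pi$, and we set $\|Z^\perp\|^2:=-Q(Z^\perp)$. Then
\begin{equation}\label{eq:proj}
Q(Z^\top)=Q(Z)+\|Z^\perp\|^2\geq Q(Z),
\end{equation}
with equality only if $Z\in\Pi$.

\begin{lemma}\label{lem:CS}
Let $a_1,\dots,a_N$ and $a_1',\dots,a_N'$ be vectors of $\RNm$ whose Gram matrices $G$ and $G'$ are positive definite. Then
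\[
\big|\det\big(\la a_i,a_j'\ra\big)\big|\geq\sqrt{\det G\,\det G'},
\]
and equality holds only if the two families span the same plane.
\end{lemma}

\begin{proof}
The quotient of the two sides is the Jacobian of the orthogonal projection from the second span to the first. By \eqref{eq:proj} all its singular values are at least $1$, and they are all equal to $1$ only if the spans coincide.
\end{proof}

Let $M$ be weakly spacelike. By Kirszbraun's theorem \cite[2.10.43]{Fe}, $M$ is contained in the graph of a $1$-Lipschitz map $u:\RN\to\R^m$. If $M$ is uniformly spacelike, $u$ can be chosen with Lipschitz constant less than $1$. We set
\[
g:=I-Du^TDu,\qquad v:=\sqrt{\det g},
\]
so that $dA=v\,dx$. This measure does not depend on the extension, since two Lipschitz maps have the same differential almost everywhere on the set where they agree. At a point where $u$ is differentiable and $v>0$ the tangent plane is spacelike, and $Z^\top$, $Z^\perp$ refer to this plane.

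\begin{lemma}\label{lem:area}
Let $K\subset\RN$ be a Borel set and let $P:K\to M$ be Lipschitz. Then the matrix $G=(\la\partial_iP,\partial_jP\ra)$ is positive semidefinite a.e. in $K$, and for every Borel function $\varphi\geq0$
\[
\int_K\varphi(P)\sqrt{\det G}\ dz=\int_M\varphi(X)\ \#P^{-1}(X)\ dA.
\]
\end{lemma}

\begin{proof}
Write $P=(p,u\circ p)$ and extend $p$ to a Lipschitz map on $\RN$. Wherever $P$ is differentiable we have $0\leq G\leq Dp^TDp$, so $\det G=0$ where $\det Dp=0$. By the Euclidean area formula \cite[3.2.3]{Fe}, $u$ is differentiable at $p(z)$ for a.e. $z$ such that $\det Dp(z)\neq0$. At these points $G=Dp^Tg(p)Dp$, that is $\sqrt{\det G}=v(p)|\det Dp|$. The claim now follows from the Euclidean area formula for $p$.
\end{proof}

In particular $dA$ is invariant under the isometries of $\RNm$. The lemma extends to maps which are Lipschitz on each set of a countable Borel partition of $K$.

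Assume now that $u$ is smooth and $|Du|<1$, where $|Du|$ is the operator norm. We denote by $\nabla$ and $\Delta$ the gradient and the Laplacian of $g$. The second fundamental form and the mean curvature vector of the graph $X=(x,u(x))$ are
\[
A_{ij}=(0,\partial_{ij}u)^\perp,\qquad H=g^{ij}A_{ij}=\Delta X.
\]
By \eqref{eq:proj},
\begin{equation}\label{eq:vertical}
\|(0,w)^\perp\|\geq|w|\qquad\forall w\in\R^m.
\end{equation}
Finally, if $X_0=(x_0,y_0)$ is a fixed point and $Z=X-X_0$, then
\begin{equation}\label{eq:lapQ}
|\nabla Q(Z)|_g^2=4Q(Z^\top),\qquad\Delta Q(Z)=2N+2\la Z,H\ra,
\end{equation}
\begin{equation}\label{eq:Zperp}
Z^\perp=\big(0,\ u-y_0-Du\,(x-x_0)\big)^\perp.
\end{equation}

\section{A Gaussian volume estimate}

In this section we show that the Gaussian volume of an entire weakly spacelike graph is at most $1$, provided that the center is suitably chosen in a prescribed timelike plane. For $Z\in\RNm$ and $s>0$ we set
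\[
\Phi(Z,s):=(4\pi s)^{-N/2}e^{-Q(Z)/4s}.
\]

\begin{proposition}\label{prop:main}
Let $M$ be the graph of a $1$-Lipschitz map $u:\RN\to\R^m$, let $x_0\in\RN$ and let $\tau>0$. Then there exists $y_0\in\R^m$ such that the point $X_0=(x_0,y_0)$ satisfies
\begin{equation}\label{eq:main}
\int_M\Phi(X-X_0,\tau)\ dA\leq1.
\end{equation}
If $u$ has Lipschitz constant $\lambda<1$ and is not affine, $y_0$ can be chosen so that the inequality is strict.
\end{proposition}

\begin{proof}
We argue in three steps.

\smallbreak
\noindent\textbf{Step 1:} \emph{$u$ is smooth, periodic in each variable, and $\sup|Du|<1$.}

Let $u(x,t)$ be the solution given by Theorem \ref{thm:flow} with initial datum $u$, and let $M_t$ be its graph. After a tangential reparametrization we have $\partial_tX=H$ and $\partial_t\,dA=-Q(H)\,dA$. We choose
\[
y_0:=u(x_0,\tau),
\]
and for $0\leq t<\tau$ we write $s=\tau-t$, $Z=X-X_0$ and $\Phi=\Phi(Z,s)$. By \eqref{eq:lapQ},
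\[
\frac{\partial_t\Phi}{\Phi}=\frac N{2s}-\frac{Q(Z)}{4s^2}-\frac{\la Z,H\ra}{2s},
\qquad
\frac{\Delta\Phi}{\Phi}=-\frac N{2s}-\frac{\la Z,H\ra}{2s}+\frac{Q(Z^\top)}{4s^2}.
\]
Therefore
\[
\partial_t\Phi+\Delta\Phi-Q(H)\Phi=-Q\Big(H+\frac{Z^\perp}{2s}\Big)\Phi=\Big\|H+\frac{Z^\perp}{2s}\Big\|^2\Phi.
\]
On $\RN\times[0,\tau]$ the map $u$, its derivatives and $g^{-1}$ are bounded. Hence $\Phi$ and its derivatives have Gaussian decay in $x$, locally uniformly for $t\in[0,\tau)$. We may thus differentiate under the integral sign, and $\int_{M_t}\Delta\Phi\,dA=0$. This gives the monotonicity formula
\begin{equation}\label{eq:mono}
\frac d{dt}\int_{M_t}\Phi\ dA=\int_{M_t}\Big\|H+\frac{Z^\perp}{2s}\Big\|^2\Phi\ dA.
\end{equation}

To compute the limit as $t\to\tau$, set
\begin{equation}\label{eq:U}
U(\xi,t):=\frac{u(x_0+\sqrt s\,\xi,t)-y_0}{\sqrt s}.
\end{equation}
Then
\[
\int_{M_t}\Phi\ dA=(4\pi)^{-N/2}\int_{\RN}e^{-\frac14(|\xi|^2-|U(\xi,t)|^2)}\,v(x_0+\sqrt s\,\xi,t)\ d\xi.
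\]
Our choice of $y_0$ implies that $U(\xi,t)\to Du(x_0,\tau)\xi$ as $t\to\tau$, and that $|U(\xi,t)|\leq\lambda'|\xi|+C$ with $\lambda'<1$. By dominated convergence, writing $g_0=g(x_0,\tau)$, the integral tends to
\[
(4\pi)^{-N/2}\int_{\RN}e^{-\frac14g_0(\xi,\xi)}\sqrt{\det g_0}\ d\xi=1.
\]
Integrating \eqref{eq:mono} we obtain
\begin{equation}\label{eq:deficit}
1-\int_M\Phi(X-X_0,\tau)\ dA=\int_0^\tau\!\!\int_{M_t}\Big\|H+\frac{Z^\perp}{2s}\Big\|^2\Phi\ dA\,dt\geq0.
\end{equation}

\smallbreak
\noindent\textbf{Step 2:} \emph{The general case of \eqref{eq:main}.}

We may assume that $\Vol(M)>0$. Let $F_j:\RN\to[-j,j]^N$ be the map which folds each coordinate onto $[-j,j]$ by successive reflections. It is $1$-Lipschitz, $4j$-periodic in each variable, and equal to the identity on $[-j,j]^N$. Let $\eta_\varepsilon$ be a standard mollifier and set
\[
u_j:=\big(1-\tfrac1j\big)\,(u\circ F_j)*\eta_{1/j}.
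\]
Step 1 applies to $u_j$. Moreover $u_j\to u$ locally uniformly and $Du_j\to Du$ a.e., so that $v_j\to v$ a.e. With $y_j:=u_j(x_0,\tau)$ we have
\begin{equation}\label{eq:approx}
(4\pi\tau)^{-N/2}\int_{\RN}\exp\Big(\frac{|u_j(x)-y_j|^2-|x-x_0|^2}{4\tau}\Big)\,v_j(x)\ dx\leq1.
\end{equation}
If $|y_j|\to\infty$ along a subsequence, the integrand would tend to $+\infty$ a.e. on the set $\{v>0\}$, which has positive measure. This is excluded by Fatou's lemma. Hence, up to a subsequence, $y_j\to y_0$, and Fatou's lemma gives \eqref{eq:main}.

\smallbreak
\noindent\textbf{Step 3:} \emph{Strict inequality.}

Suppose that $u$ has Lipschitz constant $\lambda<1$, and that the point $y_0$ of Step 2 gives equality in \eqref{eq:main}. We show that $u$ is affine. The maps $u_j$ are $\lambda$-Lipschitz, so $|u_j(x)-y_j|\leq\lambda|x-x_0|+C$. By dominated convergence the left-hand side of \eqref{eq:approx} tends to $1$.

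The estimates of Theorem \ref{thm:flow} are now uniform in $j$. Up to a subsequence, the flows $u_j(x,t)$ converge in $C^\infty_{loc}(\RN\times(0,\infty))$ to a solution $u(x,t)$ of \eqref{eq:MCF} with
\[
|Du|\leq\lambda'<1,\qquad|u(x,t)-u(x)|\leq C\sqrt t,\qquad u(x_0,\tau)=y_0.
\]
Passing to the limit in \eqref{eq:deficit} by Fatou's lemma, we find that $H+Z^\perp/2s=0$ for $0<t<\tau$. Since $H=(0,\partial_tu)^\perp$, it follows from \eqref{eq:vertical} and \eqref{eq:Zperp} that
\[
\partial_tu+\frac{u-y_0-Du\,(x-x_0)}{2s}=0.
\]
This says that the function $U$ in \eqref{eq:U} does not depend on $t$. Letting $t\to\tau$ we get $U(\xi,t)=Du(x_0,\tau)\xi$. Thus $u(\cdot,t)$ is affine for every $t\in(0,\tau)$, and so is its limit $u$ as $t\to0$.
\end{proof}

\section{The entropy inequality}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
Let $\mu=f\,dA$. Expanding the quadratic form we have
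\[
\sigma^2=\frac12\iint Q(X-X')\ d\mu(X)\,d\mu(X')\geq0,
\]
and $\sigma^2>0$ if $M$ is uniformly spacelike. Extend $M$ to the graph $\overline M$ of a map $u:\RN\to\R^m$ as in Sect. 2. Fix $\tau>0$, let $x_0$ be the $\RN$-component of $b$, and let $X_0$ be the point given by Proposition \ref{prop:main} for $\overline M$. Then $b-X_0\in\{0\}\times\R^m$, so that
\begin{equation}\label{eq:moment}
\int_MQ(X-X_0)\ d\mu=\sigma^2+Q(b-X_0)\leq\sigma^2.
\end{equation}
Write $\Phi=\Phi(X-X_0,\tau)$. From $\log r\leq r-1$ we get the pointwise inequality
\[
-f\log f\leq-f\log\Phi+\Phi-f,
\]
whose right-hand side is integrable on $M$. Hence $h(f)$ is well defined in $[-\infty,\infty)$ and, by \eqref{eq:moment},
\begin{equation}\label{eq:gibbs}
h(f)\leq\frac N2\log(4\pi\tau)+\frac{\sigma^2}{4\tau}+\Big(\int_{\overline M}\Phi\ dA-1\Big).
\end{equation}
The last term is nonpositive. Taking $\tau=\sigma^2/2N$, or letting $\tau\to0$ if $\sigma^2=0$, we obtain \eqref{eq:entropy}.

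If $M$ is uniformly spacelike, we take $u$ with Lipschitz constant less than $1$. Unless $u$ is affine, the last term in \eqref{eq:gibbs} can be made negative. So equality in \eqref{eq:entropy} forces $\overline M$ to be a spacelike affine $N$-plane. On such a plane \eqref{eq:entropy} is the classical inequality of Shannon, whose extremals are the isotropic Gaussians.
\end{proof}

\section{Volume of closed spacelike submanifolds of the pseudo-sphere}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
We denote by $X=(x,y)$ the immersion and by $g_\Sigma$, $dA_\Sigma$ the induced metric and measure.

\smallbreak
\noindent\textbf{Step 1:} \emph{$\Sigma$ is embedded, and the cone $C=\{rX;\ r>0,\ X\in\Sigma\}$ is uniformly spacelike.}

The map $(r,p)\mapsto rX(p)$ induces on $(0,\infty)\times\Sigma$ the positive definite metric $dr^2+r^2g_\Sigma$. Hence its $\RN$-component $(r,p)\mapsto rx(p)$ is a local diffeomorphism. Since $|x|\geq1$, it follows that $x/|x|:\Sigma\to\mathbb S^{N-1}$ is a local diffeomorphism. It is a covering because $\Sigma$ is compact, and a diffeomorphism because $\Sigma$ is connected and $N\geq3$. Therefore $C$ is the graph of a smooth, positively $1$-homogeneous map $u:\RN\setminus\{0\}\to\R^m$ with $|Du|<1$. By homogeneity and compactness $\sup|Du|<1$, and the claim follows.

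\smallbreak
\noindent\textbf{Step 2:} \emph{If $Q(b)\geq0$, then $\Vol(\Sigma)\leq N\omega_N$. In case of equality, $\Sigma$ is the unit sphere of a spacelike linear $N$-plane.}

On $C$ we have $Q=r^2$ and $dA=r^{N-1}dr\,dA_\Sigma$. Hence
\[
f:=\frac{N\omega_N}{\Vol(\Sigma)}\,(2\pi)^{-N/2}e^{-r^2/2}
\]
is a probability density on $C$ with finite moments. It satisfies $\int_CQf\,dA=N$, and its barycenter is a multiple of $b$. Thus $\sigma^2\leq N$, and Theorem \ref{thm:entropy} gives
\[
\log\frac{\Vol(\Sigma)}{N\omega_N}+\frac N2\log(2\pi e)=h(f)\leq\frac N2\log(2\pi e).
\]
If equality holds, then $C$ lies in a spacelike affine $N$-plane, which contains the origin because $C$ is a cone. The closed manifold $\Sigma$ is then the whole unit sphere of that plane.

\smallbreak
\noindent\textbf{Step 3:} \emph{A conformal normalization.}

We add one timelike coordinate and set $\tilde X=(X,1)$ and $\tilde b=(b,1)$ in $\R^{N,m+1}$. By Step 1,
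\[
Q(\tilde X)=0,\qquad-\la\tilde X,\tilde X'\ra=\tfrac12Q(X-X')>0\quad\hbox{for distinct }X,X'\in\Sigma.
\]
Averaging in $X'$, and then in $X$, we get $-\la\tilde X,\tilde b\ra>0$ on $\Sigma$ and
\[
R^2:=1-Q(b)=-Q(\tilde b)>0.
\]
Let $R>0$, $e_0=\tilde b/R$, and let $W$ be a negative definite subspace of dimension $m+1$ containing $e_0$. For $e$ in the compact sphere $S_W=\{e\in W;\ Q(e)=-1\}$, define on $\Sigma$ the function $\phi_e=-\la\tilde X,e\ra$. The set
\[
\mathcal O=\{e\in S_W;\ \phi_e>0\hbox{ on }\Sigma\}
\]
is open in $S_W$ and contains $e_0$. On $\mathcal O$ we consider the smooth function
\[
F(e):=\int_\Sigma\phi_e^{1-N}\ dA_\Sigma.
\]
If $e\in\partial\mathcal O$, then $\phi_e$ is nonnegative, Lipschitz, and vanishes at some point of $\Sigma$. As $\dim\Sigma=N-1$, the function $\phi_e^{1-N}$ is not integrable. By Fatou's lemma, $F\to+\infty$ at $\partial\mathcal O$. So $F$ attains its minimum at some $e\in\mathcal O$, and there
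\begin{equation}\label{eq:critical}
\int_\Sigma\phi_e^{-N}\la\tilde X,w\ra\ dA_\Sigma=0\qquad\forall w\in W\cap e^\perp.
\end{equation}

Now set $Y:=\tilde X/\phi_e-e$. Then $\la Y,e\ra=0$ and $Q(Y)=1$, so $Y$ takes values in the pseudo-sphere of $e^\perp$, a space isometric to $\RNm$. Since $Q(\tilde X)=0$ and $\la\tilde X,d\tilde X\ra=0$, the metric induced by $Y$ is $\phi_e^{-2}g_\Sigma$. Hence $Y$ is a spacelike immersion with volume $F(e)$. By \eqref{eq:critical} its barycenter is orthogonal to $W\cap e^\perp$, and it is also orthogonal to $e$. It therefore belongs to $W^\perp$, on which $Q$ is positive definite. Step 2 applies to $Y$ and gives
\begin{equation}\label{eq:F}
F(e)\leq N\omega_N.
\end{equation}

\smallbreak
\noindent\textbf{Step 4:} \emph{Conclusion.}

The mean value of $\phi_e$ on $\Sigma$ is $-\la\tilde b,e\ra=-R\la e_0,e\ra$. By the Cauchy-Schwarz inequality in $W$ it is at most $R$, with equality only if $e=e_0$. Jensen's inequality and \eqref{eq:F} yield
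\[
\Vol(\Sigma)\,R^{1-N}\leq F(e)\leq N\omega_N,
\]
which is \eqref{eq:sphere}.

If equality holds, then $e=e_0$ and $\phi_e\equiv R$, and by Step 2 the image of $Y$ is the unit sphere of a spacelike linear $N$-plane. Then $\tilde X=\tilde b+RY$ describes a round sphere in a spacelike affine $N$-plane. This plane is the affine hull of the sphere, so it lies in $\RNm\times\{1\}$. Thus $\Sigma$ is contained in the intersection of $\PS$ with a spacelike affine $N$-plane of $\RNm$. Writing such a plane as $p+\Pi$ with $p\perp\Pi$, we see that the intersection is a round sphere of center $p$ and radius $(1-Q(p))^{1/2}$. Hence it coincides with $\Sigma$. Conversely, every such sphere gives equality in \eqref{eq:sphere}.
\end{proof}

\section{Lorentz balls and the isodiametric inequality}

We first prove a version of Theorem \ref{thm:ball}(i) for measures.

\begin{proposition}\label{prop:ball}
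Let $R,V>0$ and let $M\subset\{Q\leq R^2\}$ be a bounded weakly spacelike set. Let $\mu$ be a probability measure on $M$ such that $\mu\leq V^{-1}dA$, and assume that its barycenter $b$ satisfies $Q(b)\geq0$. Then $V\leq\omega_NR^N$. If $M$ is uniformly spacelike and equality holds, then $\mu$ is the normalized volume measure of a flat ball of center $0$ and radius $R$.
\end{proposition}

\begin{proof}
By scaling we take $R=1$, and we write $\mu=f\,dA$. Discarding a set of zero volume, we may assume that $u$ is differentiable and $v>0$ at every point of $M$. The differential of $x\mapsto Q(x,u(x))$ vanishes a.e. on the set where this function equals $1$. At such a point of $M$ we would have $X^\top=0$, hence $Q(X)\leq0$, which is absurd. So $M\cap\{Q=1\}$ has zero volume, and we discard it as well.

Let $w=\sqrt{1-Q(X)}>0$. We add two spacelike coordinates and set, for $X\in M$ and $\theta\in[0,2\pi)$,
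\[
\hat X:=(X,\,w\cos\theta,\,w\sin\theta)\in\R^{N+2,m},\qquad\hat M:=\{r\hat X;\ r>0,\ X\in M,\ \theta\in[0,2\pi)\}.
\]
We have $Q(\hat X)=1$ and $Q(\hat X-\hat X')\geq Q(X-X')\geq0$. The identity
\begin{equation}\label{eq:cone}
Q(r\hat X-r'\hat X')=(r-r')^2+rr'Q(\hat X-\hat X')
\end{equation}
shows that $\hat M$ is weakly spacelike. The parametrization of $\hat M$ by $(x,r,\theta)$ is injective and locally Lipschitz, and it induces the metric $dr^2+r^2(g+dw^2+w^2d\theta^2)$. By Lemma \ref{lem:area}, the volume measure of $\hat M$ is $J\,r^{N+1}dr\,d\theta\,dA$, where, in view of \eqref{eq:lapQ} and \eqref{eq:proj},
\[
J^2=w^2\big(1+|\nabla w|_g^2\big)=1-Q(X)+Q(X^\top)\geq1.
\]

Choose $X$, $\theta$ and $r$ independently: $X$ with law $\mu$, $\theta$ uniformly, and $r$ as the norm of a standard Gaussian vector of $\R^{N+2}$. Since $\Vol(\mathbb S^{N+1})=2\pi\omega_N$, the point $r\hat X$ has on $\hat M$ the density
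\[
\hat f=\frac{\omega_Nf}{J}\,(2\pi)^{-\frac{N+2}2}e^{-r^2/2}\leq\frac{\omega_N}{V}\,(2\pi)^{-\frac{N+2}2}e^{-r^2/2}.
\]
Its moments are finite because $M$ is bounded. The mean of $Q(r\hat X)=r^2$ is $N+2$, and the barycenter is a multiple of $(b,0,0)$. Hence $\sigma^2\leq N+2$, and Theorem \ref{thm:entropy} in $\R^{N+2,m}$ gives
\[
\log\frac V{\omega_N}+\frac{N+2}2\log(2\pi e)\leq h(\hat f)\leq\frac{N+2}2\log(2\pi e).
\]
This proves that $V\leq\omega_N$.

Assume now that $M$ is uniformly spacelike and $V=\omega_N$. Then $Q(\hat X-\hat X')\geq c|\hat X-\hat X'|^2$ for some $c>0$. Since the points $\hat X$ form a bounded set, we also have
\[
|r\hat X-r'\hat X'|\leq C|r-r'|+\sqrt{rr'}\,|\hat X-\hat X'|.
\]
By \eqref{eq:cone}, $\hat M$ is uniformly spacelike. The equality case of Theorem \ref{thm:entropy} shows that $\hat M$ lies in a spacelike affine $(N+2)$-plane. Letting $r\to0$ and varying $\theta$, we see that this plane contains the origin and the two added axes. So it is of the form $\Pi\times\R^2$, with $\Pi\subset\RNm$ a spacelike linear $N$-plane. Thus $\mu$ is carried by the unit ball of $\Pi$, whose volume is $V$, and the bound $\mu\leq V^{-1}dA$ forces $\mu$ to be uniform on that ball.
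\end{proof}

The second ingredient is a Brunn-Minkowski inequality. The sum of two spacelike sets is in general not spacelike, but it contains a spacelike set of the expected volume.

\begin{proposition}\label{prop:BM}
Let $M_0,M_1\subset\RNm$ be compact uniformly spacelike sets with volumes $V_0,V_1>0$ and barycenters $b_0,b_1$, and set
\[
V:=\big(V_0^{1/N}+V_1^{1/N}\big)^N.
\]
There exists a probability measure $\mu$ with barycenter $b_0+b_1$, whose support $M$ is a compact uniformly spacelike subset of $M_0+M_1$, and such that $\mu\leq V^{-1}dA$ on $M$. If this set $M$ is a flat ball of volume $V$, then $M_0$ lies, up to a set of zero volume, in a spacelike affine $N$-plane.
\end{proposition}

\begin{proof}
Let $\mu_i=V_i^{-1}dA$ on $M_i$. Among the probability measures on $M_0\times M_1$ with marginals $\mu_0$ and $\mu_1$, let $\gamma$ maximize the integral of $\la X,Y\ra$. Since the cost is continuous and the sets are compact, $\gamma$ exists and its support $\Gamma$ is cyclically monotone (see \cite[Theorems 4.1 and 5.10]{Vi}). This means that
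\begin{equation}\label{eq:cyclic}
\sum_{l=1}^k\la X_l,Y_l-Y_{l+1}\ra\geq0
\end{equation}
for all $(X_1,Y_1),\dots,(X_k,Y_k)\in\Gamma$, where $Y_{k+1}=Y_1$. Let $\mu$ be the image of $\gamma$ under $(X,Y)\mapsto Z=X+Y$. Its barycenter is $b_0+b_1$, and its support $M$ is the image of $\Gamma$.

Denote by $z$ the $\RN$-component of $Z$. For two points of $\Gamma$, \eqref{eq:cyclic} gives $\la X-X',Y-Y'\ra\geq0$, and so
\[
|z-z'|^2\geq Q(Z-Z')\geq Q(X-X')+Q(Y-Y')\geq c\big(|X-X'|^2+|Y-Y'|^2\big).
\]
Hence $M$ is uniformly spacelike. Moreover it is a graph over a compact set $K\subset\RN$, and $X$ and $Y$ are Lipschitz functions of $z\in K$. We extend them to Lipschitz maps on $\RN$ and define, a.e. in $K$,
\[
G_0=\big(\la\partial_iX,\partial_jX\ra\big),\qquad G_1=\big(\la\partial_iY,\partial_jY\ra\big),\qquad B=\big(\la\partial_iX,\partial_jY\ra\big).
\]
By Lemma \ref{lem:area}, $G_0$ and $G_1$ are positive semidefinite. Let $\nu$ be the law of $z$. For every compact set $F\subset K$, the same lemma gives
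\[
\nu(F)\leq\mu_0(X(F))\leq V_0^{-1}\int_F\sqrt{\det G_0}\ dz,
\]
and similarly for $Y$. Therefore $\nu=\rho\,dz$, with
\begin{equation}\label{eq:rho}
d_i:=(\det G_i)^{\frac1{2N}}\geq(\rho V_i)^{\frac1N}\quad\hbox{a.e. in }K,\qquad i=0,1.
\end{equation}

We claim that $B$ is symmetric and positive semidefinite at every density point $z$ of $K$ where $X$ and $Y$ are differentiable. Given $a_1,\dots,a_k\in\RN$, there are points $z+\varepsilon a_l+o(\varepsilon)$ in $K$ as $\varepsilon\to0$. We apply \eqref{eq:cyclic} to them, noting that the sum does not change if $X(z)$ is subtracted from every $X_l$. Dividing by $\varepsilon^2$ and passing to the limit we get
\[
\sum_{l=1}^kB(a_l,a_l-a_{l+1})\geq0,\qquad a_{k+1}=a_1.
\]
For $k=2$ this says that $B(a,a)\geq0$ for all $a$. Taking $a_l=\cos(2\pi l/k)\,\xi+\sin(2\pi l/k)\,\eta$ and letting $k\to\infty$, we find $B(\eta,\xi)\geq B(\xi,\eta)$ for all $\xi,\eta\in\RN$. The claim follows.

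By Lemma \ref{lem:CS} we have $\det B\geq(d_0d_1)^N$, the case $d_0d_1=0$ being trivial. The metric of $M$ is $G=G_0+G_1+2B$. Minkowski's determinant inequality and \eqref{eq:rho} give, a.e. in $K$,
\begin{equation}\label{eq:chain}
(\det G)^{\frac1N}\geq d_0^2+d_1^2+2(\det B)^{\frac1N}\geq(d_0+d_1)^2\geq(\rho V)^{\frac2N}.
\end{equation}
Thus $\rho\leq V^{-1}\sqrt{\det G}$, that is $\mu\leq V^{-1}dA$.

Finally, suppose that $M$ is a flat ball of volume $V$, parallel to the linear plane $\Pi$. Then $K$ is a solid ellipsoid, and $\int_K\sqrt{\det G}\,dz=\int_K\rho V\,dz$. So all the inequalities in \eqref{eq:chain} are equalities a.e., and $\rho$, $d_0$, $d_1$ are positive a.e. By Lemma \ref{lem:CS}, the vectors $\partial_iX$ and the vectors $\partial_iY$ span the same plane. This plane contains the vectors $\partial_iZ$, hence it is $\Pi$. Since $X$ is Lipschitz and $K$ is convex, $X(K)$ lies in a translate of $\Pi$. As $X(K)$ is the support of $\mu_0$, the last assertion follows.
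\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
Part (i), with its equality case, is Proposition \ref{prop:ball} for $V=\Vol(M)$ and $\mu=V^{-1}dA$. We prove (ii).

\smallbreak
\noindent\textbf{Step 1:} \emph{$M$ is compact and uniformly spacelike.}

In this case $D(M)>0$. We apply Proposition \ref{prop:BM} with $M_0=M$ and $M_1=-M$, so that $V=2^N\Vol(M)$. The resulting measure has barycenter $0$ and is supported in
\[
M-M\subset\{Q\leq D(M)^2\}.
\]
By Proposition \ref{prop:ball}, $2^N\Vol(M)\leq\omega_ND(M)^N$.

If equality holds, the support of the measure is a flat ball of volume $V$. Then $M$ lies, up to a set of zero volume, in a spacelike affine $N$-plane. By the equality case of the Euclidean isodiametric inequality, $M$ is a flat ball of diameter $D(M)$ up to a set of zero volume. The converse is clear.

\smallbreak
\noindent\textbf{Step 2:} \emph{The general case.}

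By inner regularity of the volume it is enough to prove the inequality for compact $M$. For $\lambda\in(0,1)$, the set $M_\lambda=\{(x,\lambda y);\ (x,y)\in M\}$ is compact and uniformly spacelike. By \eqref{eq:dA} we have $\Vol(M_\lambda)\geq\Vol(M)$, and $D(M_\lambda)\to D(M)$ as $\lambda\to1$. The inequality follows from Step 1.

A uniformly spacelike set with finite Lorentz diameter is bounded. Its closure is compact and uniformly spacelike, and has the same Lorentz diameter. If the set gives equality, then it has the same volume as its closure, and we conclude again by Step 1.
\end{proof}

\section{Monotone operators}

We identify $\R^{N,N}$ with $\RN\times\RN$ endowed with
\[
Q(x,\xi)=x\cdot\xi=\Big|\frac{x+\xi}2\Big|^2-\Big|\frac{x-\xi}2\Big|^2.
\]

\begin{proof}[Proof of Corollary \ref{cor:monotone}]
Let $E\subset\Omega$ be the set where $T$ is differentiable. The set $M=\{(x,T(x));\ x\in E\}$ is weakly spacelike. The Gram matrix of $x\mapsto(x,T(x))$ is $D^sT$, and $E$ is a countable union of Borel sets on which $T$ is Lipschitz (see \cite[3.1.8]{Fe}). By Lemma \ref{lem:area},
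\begin{equation}\label{eq:dAT}
dA=\sqrt{\det D^sT}\ dx\quad\hbox{on }M.
\end{equation}
Hence \eqref{eq:mon1} is Theorem \ref{thm:ball}(ii).

Now let $T$ be odd, and let $M_R$ be the part of $M$ where $|x|<R$. This set is bounded and symmetric. Assume that $I_R:=\int_{M_R}e^{-Q/2}dA$ is positive, and take $f=e^{-Q/2}/I_R$ on $M_R$. Then $b=0$, and Theorem \ref{thm:entropy} gives
\[
\log I_R+\frac{\sigma^2}2=h(f)\leq\frac N2\log\frac{2\pi e\,\sigma^2}N\leq\frac N2\log(2\pi)+\frac{\sigma^2}2.
\]
Letting $R\to\infty$ we obtain \eqref{eq:mon2}.
\end{proof}

\begin{remark}\label{rem:BS}
Let us explain how Theorem \ref{thm:ball}{\rm(i)} contains \eqref{eq:BS}. Let $K$ be a convex body with the origin in its interior, and let $T$ be the Brenier map between the uniform probability measures on $K$ and $K^\circ$. It is monotone, and almost everywhere $DT$ is symmetric with $\det DT=|K^\circ|/|K|$ (see \cite{Mc}). By \eqref{eq:dAT}, its graph has volume $\sqrt{|K||K^\circ|}$ and barycenter $(c_K,c_{K^\circ})$, where $c_K$ and $c_{K^\circ}$ are the two centroids. The graph lies in $K\times K^\circ\subset\{Q\leq1\}$. Therefore $|K||K^\circ|\leq\omega_N^2$ whenever $c_K\cdot c_{K^\circ}\geq0$, and in particular when $c_K=0$.
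\end{remark}

\appendix
\section{Mean curvature flow of periodic spacelike graphs}

The estimates below are known, see \cite{LiS,LL}. We include the argument because we need constants which do not depend on the period.

\begin{theorem}\label{thm:flow}
Let $u_0:\RN\to\R^m$ be smooth and periodic in each variable, with $|Du_0|\leq\lambda<1$. Then the system
\begin{equation}\label{eq:MCF}
\partial_tu=g^{ij}\partial_{ij}u,\qquad g=I-Du^TDu,
\end{equation}
has a smooth periodic solution on $\RN\times[0,\infty)$ with $u(\cdot,0)=u_0$. It satisfies
\[
|Du|\leq\lambda'<1,\qquad|D^2u|+|\partial_tu|\leq Ct^{-1/2},
\]
where $\lambda'$ and $C$ depend only on $N$, $m$, $\lambda$. For $t\geq\delta>0$, each derivative of $u$ of positive order is bounded in terms of $N$, $m$, $\lambda$, $\delta$ and the order.
\end{theorem}

\begin{proof}
As long as $|Du|<1$, \eqref{eq:MCF} is a strictly parabolic quasilinear system on a torus, with scalar principal part. It thus has a smooth solution with $|Du|<1$ on a maximal interval $[0,t_*)$. The normal velocity of the graph is $(0,\partial_tu)^\perp=H$. After a tangential reparametrization we have $\partial_tX=H=\Delta X$.

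The first variation of the metric and the Gauss equation read
\[
\partial_tg_{ij}=-2\la H,A_{ij}\ra,\qquad\mathrm{Ric}_{ij}=\la H,A_{ij}\ra-g^{kl}\la A_{ik},A_{jl}\ra.
\]
Since the normal bundle is negative definite, $\partial_tg+2\,\mathrm{Ric}\geq0$. The timelike coordinates $y^\alpha$ solve $\partial_ty^\alpha=\Delta y^\alpha$, so Bochner's formula gives
\[
(\partial_t-\Delta)|\nabla y^\alpha|_g^2=-2|\nabla^2y^\alpha|_g^2-(\partial_tg+2\,\mathrm{Ric})(\nabla y^\alpha,\nabla y^\alpha)\leq0.
\]
Let $\lambda_1^2,\dots,\lambda_N^2$ be the eigenvalues of $Du^TDu$. By the maximum principle on the torus,
\[
\sum_{i=1}^N\frac{\lambda_i^2}{1-\lambda_i^2}=\sum_{\alpha=1}^m|\nabla y^\alpha|_g^2\leq\frac{N\lambda^2}{1-\lambda^2}.
\]
This is the gradient estimate.

Next, let $A^1,\dots,A^m$ be the symmetric matrices representing $A$ in orthonormal tangent and normal frames, and set $\|A\|^2=\sum_\alpha\mathrm{tr}(A^\alpha A^\alpha)$. Simons' identity along the flow (see \cite{LiS,LL}) is
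\[
(\partial_t-\Delta)\|A\|^2=-2\|\nabla^\perp A\|^2-2\sum_{\alpha,\beta}\big(\mathrm{tr}(A^\alpha A^\beta)\big)^2-2\sum_{\alpha,\beta}\big|A^\alpha A^\beta-A^\beta A^\alpha\big|^2.
\]
The right-hand side is at most $-\frac2m\|A\|^4$, and the maximum principle gives $\|A\|^2\leq m/2t$. By \eqref{eq:vertical} and $g\leq I$ we have $\sum_{i,j}|\partial_{ij}u|^2\leq\|A\|^2$. The bound on $\partial_tu$ follows from \eqref{eq:MCF} and the gradient estimate.

For $t\geq\delta/2$, these bounds show that $Du$ is Lipschitz in $x$ and, by interpolation, $\frac12$-H\"older in $t$. Each component of $u$ then solves a linear uniformly parabolic equation with H\"older coefficients. Interior Schauder estimates, applied repeatedly, bound all the derivatives of $u$ for $t\geq\delta$ as stated. In particular the solution extends past any finite time, so $t_*=\infty$.
\end{proof}

\begin{thebibliography}{99}

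\bibitem{AA} G. Alberti, L. Ambrosio, \emph{A geometrical approach to monotone functions in $\R^n$}, Math. Z. 230 (1999), 259--316.

\bibitem{An} B. Andrews, \emph{Contraction of convex hypersurfaces by their affine normal}, J. Differential Geom. 43 (1996), 207--230.

\bibitem{BE} H. Bahn, P. Ehrlich, \emph{A Brunn-Minkowski type theorem on the Minkowski spacetime}, Canad. J. Math. 51 (1999), 449--469.

\bibitem{BS} R. Bartnik, L. Simon, \emph{Spacelike hypersurfaces with prescribed boundary values and mean curvature}, Comm. Math. Phys. 87 (1982), 131--152.

\bibitem{CFG} U. Caglar, M. Fradelizi, O. Gu\'edon, J. Lehec, C. Sch\"utt, E. M. Werner, \emph{Functional versions of $L_p$-affine surface area and entropy inequalities}, Int. Math. Res. Not. (2016), 1223--1250.

\bibitem{Ec} K. Ecker, \emph{Mean curvature flow of spacelike hypersurfaces near null initial data}, Comm. Anal. Geom. 11 (2003), 181--205.

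\bibitem{Fa} M. Fathi, \emph{A sharp symmetrized form of Talagrand's transport-entropy inequality for the Gaussian measure}, Electron. Commun. Probab. 23 (2018).

\bibitem{Fe} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{Hu} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990), 285--299.

\bibitem{KMW} Y.-H. Kim, R. J. McCann, M. Warren, \emph{Pseudo-Riemannian geometry calibrates optimal transportation}, Math. Res. Lett. 17 (2010), 1183--1197.

\bibitem{KW} A. V. Kolesnikov, E. M. Werner, \emph{Blaschke-Santal\'o inequality for many functions and geodesic barycenters of measures}, Adv. Math. 396 (2022).

\bibitem{Kup} G. Kuperberg, \emph{From the Mahler conjecture to Gauss linking integrals}, Geom. Funct. Anal. 18 (2008), 870--892.

\bibitem{LL} B. Lambert, J. D. Lotay, \emph{Spacelike mean curvature flow}, J. Geom. Anal. 31 (2021), 1291--1359.

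\bibitem{LS} B. Lambert, J. Scheuer, \emph{Isoperimetric problems for spacelike domains in generalized Robertson-Walker spaces}, J. Evol. Equ. 21 (2021), 377--389.

\bibitem{LiS} G. Li, I. M. C. Salavessa, \emph{Mean curvature flow of spacelike graphs}, Math. Z. 269 (2011), 697--719.

\bibitem{Lut} E. Lutwak, \emph{The Brunn-Minkowski-Firey theory II. Affine and geominimal surface areas}, Adv. Math. 118 (1996), 244--294.

\bibitem{Mc} R. J. McCann, \emph{A convexity principle for interacting gases}, Adv. Math. 128 (1997), 153--179.

\bibitem{Mi} G. J. Minty, \emph{Monotone (nonlinear) operators in Hilbert space}, Duke Math. J. 29 (1962), 341--346.

\bibitem{NT1} S. Nakamura, H. Tsuji, \emph{The functional volume product under heat flow}, arXiv:2401.00427.

\bibitem{NT2} S. Nakamura, H. Tsuji, \emph{A generalized Legendre duality and Gaussian saturation}, arXiv:2409.13611.

\bibitem{Sch} R. Schneider, \emph{Convex Bodies: The Brunn-Minkowski Theory}, second edition, Cambridge University Press, 2014.

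\bibitem{Th} B. S. Thorpe, \emph{A regularity theorem for graphic spacelike mean curvature flows}, Pacific J. Math. 255 (2012), 463--487.

\bibitem{TW} C.-J. Tsai, K.-H. Wang, \emph{An isoperimetric-type inequality for spacelike submanifold in the Minkowski space}, Int. Math. Res. Not. (2022), 128--139.

\bibitem{Vi} C. Villani, \emph{Optimal Transport: Old and New}, Springer, 2009.

\bibitem{YMW} N. Ye, X. Ma, D. Wang, \emph{The Fenchel-type inequality in the 3-dimensional Lorentz space and a Crofton formula}, Ann. Global Anal. Geom. 50 (2016), 249--259.

\end{thebibliography}

\end{document}
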